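\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[height=22.5cm,width=15cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\parag}[1]{\paragraph{\sc #1.}}
\newcommand{\fin}{\hfill$\blacksquare$}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\PGL}{\mathrm{PGL}_2}

\begin{document}

\title{Asymptotically conical Calabi--Yau metrics\\ with the same periods.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract.}
In every complex dimension $n\geq 3$ we construct a complex manifold carrying a continuum of asymptotically conical Calabi--Yau metrics with the same K\"ahler class, the same volume form and the same asymptotic cone, no two of which are related by a diffeomorphism and a scaling. Kronheimer's Torelli theorem therefore fails in every dimension greater than two. In dimension four we obtain such a family with exact K\"ahler forms on a smooth affine variety. This gives a negative answer to a question of Conlon and Hein. We also find a non-flat asymptotically conical Calabi--Yau fourfold on which both the K\"ahler form and the holomorphic volume form are exact.

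\bigskip

AMS Classification (2020): 32Q25, 53C25, 14J45, 14B07.

\bigskip

Key words: Calabi--Yau cones, periods, Torelli theorem, K-stability, deformations of negative weight.

\tableofcontents

\section{Introduction}

We study to what extent an asymptotically conical (AC) Calabi--Yau metric $\omega$ in complex dimension $n$ is determined by the following data:
\begin{enumerate}
\item the complex manifold $M$, with a holomorphic volume form $\Omega$ such that $\omega^n=i^{n^2}\Omega\wedge\overline\Omega$;
\item the class $\kk=[\omega]\in H^2(M,\R)$;
\item the asymptotic cone $(X,\omega_0)$, which by definition has a smooth link.
\end{enumerate}
For $n=2$ the classes $[\omega]$ and $[\Omega]$ already determine the metric up to isometry. This is Kronheimer's Torelli theorem [K.~89].

\smallskip

In higher dimension the existence theory goes back to Tian and Yau [T.-Y.~91], and Conlon and Hein [C.-H.~24] have classified AC Calabi--Yau manifolds: they are the K\"ahler crepant resolutions of the deformations of negative weight of their cones. Their construction gives, in each K\"ahler class, a metric $\omega_\gamma$ asymptotic to $\gamma^*\omega_0$ for every automorphism $\gamma$ of $X$ commuting with the dilations. They ask whether this parameter is always accounted for by diffeomorphisms and scaling ([C.-H.~24], section 1.4, question (4); see also [C.-H.~13], Remark 2.6).

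The results known for smooth links are uniqueness results. A metric is unique in its class once its asymptotics are prescribed at a polynomial rate [C.-H.~13]. Uniqueness up to scaling and diffeomorphism is proved for several cones in [C.-H.~24], and Liouville theorems for uniformly equivalent metrics are proved in [Kl.~25] and [Be.~26]. In the opposite direction, the closest earlier result is that of Chiu [Chi.~22], who found inequivalent Calabi--Yau metrics on $\C^3$ with tangent cone $\C\times A_2$. That cone has a singular link, so those metrics are not AC.

\bigskip

We answer the question in the negative. Call two metrics {\bf homothetic} if one is isometric to a constant multiple of the other.

\smallskip

The first non-uniqueness theorem \ref{first} gives, for every $n\geq3$, a continuum of pairwise non-homothetic AC Calabi--Yau metrics for which the data 1, 2 and 3 are the same. The metrics are moreover uniformly equivalent. By Kronheimer's theorem the range of dimensions is optimal.

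\smallskip

The second non-uniqueness theorem \ref{second} gives such a family on a smooth affine fourfold, with $\kk=0$. Here the parameter cannot even be traded for a rescaling of the K\"ahler class. The cone is the one over the quintic del Pezzo threefold. Another smoothing of this cone is a non-flat AC Calabi--Yau manifold with $[\omega]=0$ and $[\Omega]=0$ (theorem \ref{zero}).

\smallskip

In both constructions a non-compact group of automorphisms of $X$ preserves the holomorphic volume form but moves a deformation of negative weight. To tell the metrics apart we use the filtration of holomorphic functions by their growth (proposition \ref{homothety}). This tool comes from [D.-S.~17], and [Chi.~22] uses it for the same purpose.

\section{Deformations of negative weight and their metrics.}

\subsection{Preliminaries.}

Throughout, $n\geq3$. A {\bf positive grading} of an affine variety is a grading of its coordinate ring by non-negative real numbers, with only the constants in degree $0$. It defines a vertex $o$ and dilations $\delta_\rho$, $\rho>0$, with $\delta_\rho^*f=\rho^df$ for $f$ of degree $d$. A tensor $\alpha$ has degree $d$ if $\delta_\rho^*\alpha=\rho^d\alpha$.

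A {\bf Calabi--Yau cone} is a positively graded normal variety $X=\Spec R$ of dimension $n$, smooth outside $o$, with a holomorphic volume form $\Omega_0$ of degree $n$ and a K\"ahler cone metric $\omega_0$ on $X\setminus o$. We require that the homotheties of the cone be the $\delta_\rho$ and that $\omega_0^n=i^{n^2}\Omega_0\wedge\overline\Omega_0$. The radius function is denoted by $r$. For a tensor, $\alpha=O(r^a)$ means that $|\nabla^j\alpha|\leq C_jr^{a-j}$ at infinity for all $j\geq0$.

\begin{defn}\label{def}
A {\bf deformation of negative weight} of $X$ is a positively graded affine variety $\W$ with a homogeneous function $t$ of degree $\tau>0$ such that $\OO(\W)/(t)=R$ as graded algebras. We put $W:=\{t=1\}$, and we assume that
\begin{enumerate}[i)]
\item $\Omega_0$ extends to a relative holomorphic volume form $\Omega_t$ of degree $n$ on a dilation invariant neighbourhood of $X\setminus o$ in $\W$;
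\item $W$ is normal, and we are given a projective resolution $M\to W$, an isomorphism over the smooth locus, on which $\Omega_1$ extends to a holomorphic volume form $\Omega$.
\end{enumerate}
\end{defn}

This is a convenient special case of the notion used in [C.-H.~24].

\begin{lemma}\label{chart}
There is a diffeomorphism $\Phi$ from a set $\{r>r_0\}\subset X$ onto the complement of a compact subset of $W$ with the following property. If $\alpha=(\alpha_t)$ is a smooth relative $p$-form of degree $d$ on a dilation invariant neighbourhood of $X\setminus o$, then $\Phi^*\alpha_1-\alpha_0=O(r^{d-p-\tau})$.
\end{lemma}

\parag{Proof}
Embed $\W$ in an affine space by homogeneous functions, and extend $r$ to a function of degree $1$ which is smooth and positive outside $o$. The function $t$ is flat, so it is a submersion along $X\setminus o$. Its restriction to the compact set $\{r=1,\ t\in\R\}$ is then a submersion along the link $L:=X\cap\{r=1\}$. By Ehresmann's theorem this restriction has a trivialization $\Psi(x,t)$, $x\in L$, $|t|<\varepsilon$, with $\Psi(x,0)=x$. Extend it equivariantly by
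$$\Psi(\delta_\rho x,t):=\delta_\rho\Psi(x,\rho^{-\tau}t)\qquad (x\in L,\ |t|<\varepsilon\rho^\tau),$$
and put $\Phi:=\Psi(\cdot,1)$. The image of $\Phi$ is $W\cap\{r>\varepsilon^{-1/\tau}\}$.

The forms $\beta_t:=\Psi(\cdot,t)^*\alpha_t$ are smooth in $t$. So on $\{1\leq r\leq2\}$ every $C^j$ norm of $\beta_t-\beta_0$ is bounded by a multiple of $|t|$. The estimate now follows from $\delta_\rho^*(\beta_1-\beta_0)=\rho^d(\beta_{\rho^{-\tau}}-\beta_0)$. \fin

\bigskip

We say that a form $\omega$ on $M$ is {\bf asymptotic to} a $2$-form $\omega'$ of degree $2$ on $X\setminus o$ if $\Phi^*\omega-\omega'=O(r^{-\varepsilon})$ for some $\varepsilon>0$.

\parag{Remark}
Let $\gamma:\W\to\W'$ be a graded isomorphism between two deformations of $X$, preserving $t$ and lifting to an isomorphism $M\to M'$. The maps $\Psi'(\cdot,t)^{-1}\circ\gamma\circ\Psi(\cdot,t)$ form a smooth equivariant family, equal to $\gamma|_X$ for $t=0$. The same scaling argument shows that if $\omega$ on $M'$ is asymptotic to $c\,\omega_0$, then $\gamma^*\omega$ is asymptotic to $c\,\gamma^*\omega_0$. Two metrics of degree $2$ on $X\setminus o$ are uniformly equivalent. Hence all the metrics on $M$ obtained in this way are uniformly equivalent. \hfill$\square$

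\bigskip

The lemma gives $\Phi^*\Omega-\Omega_0=O(r^{-\tau})$, so the existence theorem of Conlon and Hein ([C.-H.~13], Theorem 2.4) applies. We use it in the following form. The finitely many rates excluded there are avoided by decreasing $\varepsilon$.

\begin{thm}[Conlon--Hein]\label{existence}
Let $\kk\in H^2(M,\R)$ contain a K\"ahler form which, outside a compact set, is cohomologous to a real $(1,1)$-form $\beta$ with $\Phi^*\beta=O(r^{-\varepsilon})$, $\varepsilon>0$. Then for every $c>0$ there is a Ricci-flat K\"ahler form $\omega_c\in\kk$ asymptotic to $c\,\omega_0$.
\end{thm}

The logarithm of the ratio of $\omega_c^n$ to $i^{n^2}\Omega\wedge\overline\Omega$ is pluriharmonic and tends to $n\log c$ at infinity. The maximum principle gives
\begin{equation}\label{volume}
\omega_c^n=c^n\,i^{n^2}\Omega\wedge\overline\Omega .
\end{equation}

\subsection{Homotheties and the growth of functions.}

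Let $A:=\OO(W)=\OO(\W)/(t-1)$, and let $A_d\subset A$ be the finite dimensional space spanned by the images of the homogeneous functions of degree $\leq d$. As $t$ is not a zero divisor and $\tau>0$, the associated graded algebra is
$$\bigoplus_d A_d/A_{<d}=R .$$
For $f\in A_d$ with image $\ini(f)\in R_d$, lemma \ref{chart} gives $\Phi^*f=\ini(f)+o(r^d)$. Therefore
$$\|f\|_d:=\limsup_{r\to\infty}\,r^{-d}|f|=\sup_L|\ini(f)|$$
induces a norm on $A_d/A_{<d}$.

A holomorphic function of polynomial growth on $M$ descends to the normal variety $W$. It is meromorphic on a normal projective compactification of $W$, so it belongs to $A$. Thus $A_d$ is exactly the space of holomorphic functions on $M$ bounded at infinity by a multiple of $r^d$.

\begin{prop}\label{homothety}
Let $M$ and $M'$ be as in definition \ref{def}, for the same non-flat cone $X$. Let $g$ and $g'$ be K\"ahler metrics on $M$ and $M'$, asymptotic to $c\,\omega_0$ and $c'\omega_0$. Assume that $(M,g)$ has no parallel holomorphic symplectic form. Let $F:M\to M'$ be a diffeomorphism with $F^*g'=a\,g$ for a constant $a>0$, and put $\kappa:=(ac/c')^{1/2}$. Then:
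\begin{enumerate}[1)]
\item $F$ is holomorphic or antiholomorphic, and $(r\circ F)/r\to\kappa$ at infinity.
\item The map $F^\sharp:f\mapsto f\circ F$ (respectively $f\mapsto\overline{f\circ F}$) is a linear (respectively antilinear) ring isomorphism $A'\to A$. It maps $A'_d$ onto $A_d$, and $\|F^\sharp f\|_d=\kappa^d\|f\|_d$.
\end{enumerate}
\end{prop}

\parag{Proof}
Let $\Pi$ be a parallel orthogonal projector of the real tangent bundle of $M$. The metrics $\rho^{-2}\delta_\rho^*\Phi^*g$ converge smoothly on compact subsets of $X\setminus o$ to a multiple of the cone metric. So the tensors $\delta_\rho^*\Phi^*\Pi$ subconverge to a parallel projector of the same rank on $X\setminus o$. By Gallot's theorem [G.~79], a cone over a compact manifold is flat if its holonomy is reducible. Hence $\Pi=0$ or $\Pi=1$, and the holonomy of $g$ is irreducible.

Let $\omega$ and $\omega'$ be the K\"ahler forms. The $(2,0)$ part of the parallel form $F^*\omega'$ has a parallel kernel, so it is zero or symplectic. By hypothesis it is zero. Then $F^*\omega'$ is a parallel real $(1,1)$-form, and irreducibility makes it a multiple of $\omega$. So $F$ preserves the complex structure up to sign.

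The distance to a fixed point is $(\sqrt c+o(1))\,r$ on $M$ and $(\sqrt{c'}+o(1))\,r$ on $M'$, and $F$ multiplies distances by $\sqrt a$. This proves 1). Assertion 2) follows from the description of $A_d$ by growth. \fin

\section{A cone with a torus action of complexity one.}

\subsection{The equation.}

Put $k:=n-3$ and
$$P_t:=z^2+w^3+xyu^2+t\,yuw .$$
This polynomial is homogeneous for the action of a group $H_1=\C^*$, and for a grading $\deg_s$ depending on $s\in\R$, with the following weights:
$$
\begin{array}{c|cccccc|c}
 & x & y & u & z & w & t & P_t\\ \hline
H_1 & 3 & 1 & -5 & -3 & -2 & 0 & -6\\
\deg_s & 2-4s & 0 & 5s-1 & 3s & 2s & 1-s & 6s
\end{array}
$$
Let $B$ be the ring of $H_1$-invariants of $\C[x,y,u,z,w,t]/(P_t)$. It is a free $\C[t]$-module, with basis the monomials
\begin{equation}\label{basis}
x^iy^lu^jz^ew^p,\qquad e\in\{0,1\},\quad l=5j+3e+2p-3i\geq0 .
\end{equation}
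The degree of such a monomial is an affine function of $i$. Its values for $i=0$ and for $l=0$ are
$$(5s-1)j+3se+2sp\qquad\text{and}\qquad \tfrac13(7-5s)j+(2-s)e+\tfrac23(2-s)p .$$
So every non-constant monomial (\ref{basis}) has positive degree when $\frac15<s<\frac75$.

Write $B=\bigoplus_{m\geq0}B_m$ for the integral grading $\deg_1$, so that $B_0=\C[t]$. Let $\sigma$ be the corresponding action of $\C^*$; it preserves $t$. Introduce variables $v_0,\dots,v_k$ with $\deg_s v_i=0$, and set
$$\W:=\Spec\bigoplus_{m\geq0}B_m\otimes\C[v_0,\dots,v_k]_{(k+1)m}.$$
This is the quotient of $\Spec B\times\C^{k+1}$ by the group $H_2=\C^*$ acting through $\sigma^{k+1}$ on the first factor and with weight $-1$ on the second. Let $W_t$ be the fibres of $t$, and put $X:=W_0$ and $W:=W_1$. Each $W_t$ has dimension $n$, and
$$W_t=\Spec S_t^H,\qquad S_t:=\C[x,y,u,z,w,v_0,\dots,v_k]/(P_t),\qquad H:=H_1\times H_2 .$$
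For $n=3$ we have $\W=\Spec B$, and we omit the variable $v_0$ and the group $H_2$.

The set
$$N:=\{x=y=0\}\cup\{u=z=w=0\}\cup\{v=0\}\subset\Spec S_t$$
is mapped to a single point $o\in W_t$. At each of the two quotient steps, a point outside $N$ has non-zero coordinates of both positive and negative weight, so it is stable. Hence $W_t\setminus o$ is the geometric quotient of the complement of $N$.

\begin{lemma}\label{algebra}
\begin{enumerate}[1)]
\item The varieties $W_t$ are normal and smooth outside $o$. The $W_t\setminus o$ carry a relative holomorphic volume form $\Omega_t$ with $\deg_s\Omega_t=1$ for all $s$.
\item The divisor class group of $W_t$ is the character group of $H$.
\item The varieties $X$ and $W$ are not isomorphic.
\end{enumerate}
\end{lemma}

\parag{Proof}
At a singular point of $\{P_t=0\}$ the derivatives in $z,x,w,y$ give in turn $z=0$, $yu=0$, $w=0$ and $xu=0$. So the singular locus of $\Spec S_t$ is
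$$\{u=z=w=0\}\cup\{x=y=z=w=0\}\subset N .$$
It has codimension $2$, so $S_t$ and $S_t^H$ are normal.

The action of $H$ is free outside $N$. Indeed $v\neq0$ forces the $H_2$ component of a stabilizing element to be trivial. If $y\neq0$, so is the $H_1$ component. If $y=0$, then $x\neq0$ and $z^2+w^3=0$, so $u\neq0$ or $w\neq0$; and $3$ is prime to $5$ and to $2$. Hence $W_t\setminus o$ is smooth.

The residue of $dx\wedge dy\wedge du\wedge dz\wedge dw/P_t$ has weight $0$ under $H_1$ and degree $1$ for $\deg_s$. Its product with $dv_0\wedge\dots\wedge dv_k$ is therefore $H$-invariant. Contracting with the generators of the action of $H$ gives $\Omega_t$. This proves 1).

The elements $y$ and $u$ of $S_t$ are prime, since $z^2+w^3$ is irreducible. Inverting them lets us eliminate $x$ and leaves a localized polynomial ring. So $S_t$ is factorial by Nagata's criterion. Its units are constant, since $P_t$ is homogeneous for the positive weights $(1,3,1,3,2)$ of $(x,y,u,z,w)$. As $H$ acts freely outside $N$ and $N$ has codimension $2$, the line bundles on $W_t\setminus o$ correspond bijectively to the characters of $H$. This proves 2), and shows that $S_t$ is the Cox ring of $W_t$ (see [A.-D.-H.-L.~15], chapter 1).

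An isomorphism $X\simeq W$ would thus give $S_0\simeq S_1$. At a general point of the largest component $\{u=z=w=0\}$ of the singular locus, the tangent cone of $\Spec S_t$ is defined by the quadratic form $z^2+xy\,u^2+ty\,uw$ in $(u,z,w)$. Its rank is $2$ for $t=0$ and $3$ for $t=1$. This proves 3). \fin

\subsection{The crepant resolution.}

\begin{prop}\label{resolution}
There is a projective resolution $M\to W$, an isomorphism over $W\setminus o$, on which $\Omega_1$ extends to a holomorphic volume form $\Omega$ and to which $\sigma$ lifts. The manifold $M$ has no holomorphic symplectic form.
\end{prop}

\parag{Proof}
Suppose first that $n=3$. The quotient $Y:=\{P_1=0,\ (x,y)\neq0\}/H_1$ is projective over $W$ and isomorphic to it over $W\setminus o$. Forgetting $z$ presents $Y$ as a double cover of $Z_0:=\{(x,y,u,w):(x,y)\neq0\}/H_1$. There are two charts.
\begin{itemize}
\item For $y\neq0$ we set $y=1$. Then $Z_0=\C^3$, and $Y$ is given by $-z^2=w^3+xu^2+uw$.
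\item For $x\neq0$ we set $x=1$. Then $Z_0=\C^3/\mu_3$, where $\mu_3$ acts by scalars on $(y,u,w)$ and trivially on $z$, and $Y$ is given by $-z^2=w^3+yu^2+yuw$.
\end{itemize}
Let $Z_1\to Z_0$ be the blow-up of the singular point. It replaces $\C^3/\mu_3$ by the total space of $\OO_{\PP^2}(-3)$, on which $dy\wedge du\wedge dw$ is a volume form. The branch divisor of the induced double cover is $\Sigma+\Delta$, where $\Sigma\simeq\PP^2$ is the zero section. In the second chart $\Delta$ is the inverse image of the plane cubic $w^3+yu^2+yuw=0$. Locally on $Z_1$ we have
\begin{equation}\label{root}
\Omega_1=\frac{\text{a holomorphic volume form}}{\sqrt{\text{an equation of the branch divisor}}}\ .
\end{equation}
Property (\ref{root}) persists if we blow up a smooth curve along which the branch divisor has multiplicity $2$ and replace that divisor by its strict transform. Indeed the numerator and the denominator both acquire a simple zero along the exceptional divisor. This is the usual way of resolving Calabi--Yau double covers; see for instance [Cy.-Hu.~07].

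The only singular point of the cubic is $(1:0:0)$, and in the first chart the derivative in $x$ is $u^2$. So $\Delta$ is singular only along the smooth curve $\Gamma=\{u=w=0\}$. Along $\Gamma$ it has two smooth transverse branches, since the quadratic forms $u(xu+w)$ and $u(u+w)$ are non-degenerate in $(u,w)$. Blow up $\Gamma$. The strict transforms of $\Sigma$ and $\Delta$ are smooth. They meet transversally along the normalization of the cubic, because near $\Sigma$ everything is pulled back from $\PP^2$. Blow up this second curve. The branch divisor is now smooth.

The resulting double cover $M_3$ is smooth, and by (\ref{root}) the form $\Omega_1$ extends to a volume form on it. All the centres lie over $o$ and are invariant under $\sigma$. So $M_3\to W$ is an equivariant projective resolution, and an isomorphism over $W\setminus o$.

For $n>3$ put $M:=\big(M_3\times(\C^{k+1}\setminus0)\big)/H_2$, a bundle over $\PP^k$ with fibre $M_3$. It is projective over the corresponding bundle with fibre $\Spec B/(t-1)$. The latter is a GIT quotient, and is projective over the affine quotient $W$. Over the chart $v_0=1$ of $\PP^k$, the form $\Omega_1$ is a constant multiple of the product of the volume form of $M_3$ with $dv_1\wedge\dots\wedge dv_k$. The other charts are similar, so $\Omega_1$ extends to a volume form on $M$.

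In all dimensions $\Sigma$ gives a smooth rational projective hypersurface of $M$, on which every holomorphic $2$-form restricts to zero. A hyperplane in a symplectic space of dimension $>2$ is not isotropic, and the last assertion follows. \fin

\subsection{The cone metric.}

\begin{prop}\label{cone}
There is a number $s_0\in\,]\frac15,1[$ such that $X$, with the grading $n\deg_{s_0}$ and the form $\Omega_0$, is a Calabi--Yau cone. This cone is not flat.
\end{prop}

The essential point is the inequality $s_0<1$. It gives $t$ a positive degree, so that $\W$ is a deformation of negative weight.

Let $T$ be the quotient by $H$ of the group of diagonal transformations of the variables which multiply $z^2$, $w^3$ and $xyu^2$ by the same factor. It is a torus of dimension $n-1$ acting on $X$. Two $H$-invariant Laurent monomials have the same $T$-weight if and only if their ratio is of the form
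\begin{equation}\label{ratio}
(z^2/w^3)^a\,(xyu^2/w^3)^b,\qquad a,b\in\Z .
\end{equation}
On $X$ this ratio equals $\zeta^a(-1-\zeta)^b$, where $\zeta:=z^2/w^3$.

We apply the theorem of Collins and Sz\'ekelyhidi ([C.-S.~19], Theorem 1.1 and section 2). Let $\xi$ be a positive grading of $X$ coming from $T$, for which $\Omega_0$ has degree $n$. Suppose that every $T$-equivariant test configuration with normal central fibre has non-negative Futaki invariant, and that this invariant vanishes only if the central fibre is isomorphic to $(X,\xi)$. Their theorem then gives a Ricci-flat K\"ahler cone metric with the dilations defined by $\xi$. They also show that the Futaki invariants of all the product configurations coming from $T$ vanish when $\xi$ is a critical point of
$$\operatorname{vol}(\xi):=\lim_{\varepsilon\to0}\ \varepsilon^n\sum_d e^{-\varepsilon d}\dim R_d$$
among the gradings which give $\Omega_0$ the degree $n$. This is the volume minimization of [M.-S.-Y.~08]. We therefore need two lemmas.

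\begin{lemma}\label{critical}
There is an $s_0\in\,]\frac15,1[$ such that $n\deg_{s_0}$ is such a critical point.
\end{lemma}

\parag{Proof}
The affine space of gradings in question has dimension $k+1$. Its directions are the variation of $s$ and the variations, with sum zero, of the weights of the $v_i$. At $n\deg_s$ the derivative of $\operatorname{vol}$ in the latter directions vanishes, by symmetry in the $v_i$.

Put $\ell_s:=(2-4s)i+(5s-1)j+2sp$ and $\mathcal C:=\{(i,j,p)\in\R_{\geq0}^3:3i\leq5j+2p\}$. A monomial (\ref{basis}) lying in $B_m$ contributes $\binom{(k+1)m+k}{k}$ basis elements to $R$. Passing from sums to integrals, we see that $\operatorname{vol}(n\deg_s)$ is a positive constant times
$$I_k(s):=\int_{\mathcal C}\ell_1^{\,k}\,e^{-\ell_s}\,di\,dj\,dp=(k+2)!\int_Q\ell_s^{-k-3}\,d\mu .$$
Here $Q:=\mathcal C\cap\{\ell_1=1\}$, and the finite measure $\mu$ does not depend on $k$. For $k=0$, integrating first in $i$ gives
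$$I_0(s)=\frac1{2-4s}\Big[\frac1{2s(5s-1)}-\frac9{(7-5s)(4-2s)}\Big]=\frac{7+10s}{2s(5s-1)(7-5s)(2-s)} .$$
So $I_0(s)\to+\infty$ as $s\to\frac15$, and
$$\frac{I_0'(1)}{I_0(1)}=\frac{10}{17}-1-\frac54+\frac52+1>0 .$$
By H\"older's inequality, $I_k(s)\to+\infty$ as $s\to\frac15$ for every $k$. The derivative $I_k'(1)=-(k+3)!\int_Q\partial_s\ell_s\,d\mu$ has a sign independent of $k$, so it is positive. Hence $I_k$ attains its minimum on $]\frac15,1]$ at an interior point. \fin

\bigskip

The second lemma is an instance of an observation of Ilten and S\"u{\ss} on torus actions of complexity one with three multiple fibres ([I.-S.~17]; see [S\"u.~18] for cones). We check it directly.

\begin{lemma}\label{product}
Every $T$-equivariant test configuration of $X$ with normal central fibre is a product, given by a one-parameter subgroup of $T$.
\end{lemma}

\parag{Proof}
The central fibre is a normal cone, hence integral. Its ring is therefore $\operatorname{gr}_\nu R$ for a $T$-invariant valuation $\nu$ of $\C(X)$ with integer values, and it has the same $T$-weights as $R$.

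By (\ref{ratio}), the ratio of two non-zero elements of $R$ with the same weight lies in $\C(\zeta)$. If $\nu$ is trivial on $\C(\zeta)$, the value of $\nu$ on an eigenfunction is thus an additive function of its weight. Then $\nu$ comes from a one-parameter subgroup of $T$, as claimed.

Otherwise $\nu$ is centred at a point of the projective $\zeta$-line. The monomials $z^2$, $w^3$, $xyu^2$ correspond to the three distinct points $\zeta=0,\infty,-1$. So for two of these monomials the ratio $\varrho$ is finite and non-zero at the centre, and the initial form $\ini_\nu(\varrho)$ is a non-zero constant. For each of the three pairs, the table gives an $H_1$-invariant Laurent monomial $\varphi$ and an $H_1$-invariant monomial $f$ with $\varphi^2=\varrho f$.
$$
\begin{array}{c|c|c}
\varrho & \varphi & f\\ \hline
z^2/w^3 & yz/w & y^2w\\
z^2/(xyu^2) & zw/u & xyw^2\\
w^3/(xyu^2) & y^2zw^2/u & xy^5z^2w
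\end{array}
$$
The values of $\deg_1\varphi$ are $1,1,3$. If $n>3$ we multiply $\varphi$ by $v_0^{(k+1)\deg_1\varphi}$, and $f$ by the square of this factor. Then $\varphi\in\C(X)$ and $f\in R$.

In the fraction field of $\operatorname{gr}_\nu R$, the square of $\ini_\nu(\varphi)$ is a constant multiple of $\ini_\nu(f)$. By normality $\ini_\nu(\varphi)\in\operatorname{gr}_\nu R$. So $R$ contains a monomial with the weight of $\varphi$, and this monomial is the product of $\varphi$ with an expression (\ref{ratio}). The exponents of $z$ and $x$ force $a\geq0$ and $b\geq0$. In the last two rows the exponent of $u$ forces $b\geq1$. In all three rows the exponent of $w$ is then negative, a contradiction. \fin

\parag{Proof of proposition \ref{cone}}
The two lemmas and the theorem quoted above give a Ricci-flat K\"ahler cone metric $\omega_0$. The logarithm of the ratio of $\omega_0^n$ to $i^{n^2}\Omega_0\wedge\overline\Omega_0$ is pluriharmonic and dilation invariant, hence constant. We rescale $\omega_0$ to make it zero. A flat K\"ahler cone is a quotient of $\C^n$ by a finite group and has a finite class group. So $X$ is not flat, by lemma \ref{algebra}. \fin

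\subsection{The first non-uniqueness theorem.}

\begin{thm}\label{first}
For every $n\geq3$ there exist a quasi-projective manifold $M$ of dimension $n$, a holomorphic volume form $\Omega$, a class $\kk\in H^2(M,\R)$ and a Calabi--Yau cone $X$ with the following property. There are AC Calabi--Yau metrics $\eta_c$, $c>0$, on $M$, all uniformly equivalent and all with asymptotic cone $X$, such that
$$[\eta_c]=\kk,\qquad \eta_c^n=i^{n^2}\Omega\wedge\overline\Omega ,$$
and $\eta_c$ is not homothetic to $\eta_{c'}$ for $c\neq c'$.
\end{thm}

\parag{Proof}
By lemma \ref{algebra} and propositions \ref{resolution} and \ref{cone}, we are in the situation of definition \ref{def}. Let $\mathcal L$ be an ample line bundle on $M$ and put $\kk:=c_1(\mathcal L)$. This class is integral. It is non-zero because $M$ contains compact curves.

On $W\setminus o$ the bundle $\mathcal L$ is associated with a character of $H$. It therefore extends to a line bundle on the union of the $W_t\setminus o$, on which the dilations act. The Chern form of a dilation invariant Hermitian metric has degree $0$. By lemma \ref{chart}, its restriction $\beta$ to $W\setminus o$ satisfies $\Phi^*\beta=O(r^{-2})$. So theorem \ref{existence} provides Ricci-flat forms $\omega_c\in\kk$ asymptotic to $c\,\omega_0$.

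We have $\sigma_\theta^*\Omega=\theta\,\Omega$ for $\theta\in\C^*$. Put
$$\eta_c:=\sigma_\theta^*\omega_c\qquad\text{with}\quad\theta:=c^{-n/2}.$$
By (\ref{volume}) the volume form of $\eta_c$ is $i^{n^2}\Omega\wedge\overline\Omega$. Its class is $\kk$, because $\C^*$ is connected. Its asymptotic cone is $(X,c\,\omega_0)$, which a dilation identifies with $(X,\omega_0)$. The uniform equivalence follows from the remark after lemma \ref{chart}.

Suppose that $\eta_c$ and $\eta_{c'}$ are homothetic. Then so are $\omega_c$ and $\omega_{c'}$, by a diffeomorphism $F$ to which proposition \ref{homothety} applies. It gives $F^*\omega_{c'}=\pm a\,\omega_c$, hence $F^*\kk=\pm a\,\kk$. As $F^*$ permutes the integral classes on the line $\R\kk$, we have $a=1$. Thus $\kappa^2=c/c'$.

The map $\Theta:=(F^\sharp)^2$ is an automorphism of the $\C$-algebra $A$ which preserves each $A_d$. On $A_d/A_{<d}$ it multiplies the norm by $\kappa^{2d}$, so all its eigenvalues there have modulus $\kappa^{2d}$. Assume that $c\neq c'$, so that these moduli are distinct for distinct $d$. Let $A^d\subset A$ be the sum of the generalized eigenspaces of $\Theta$ for the eigenvalues of modulus $\kappa^{2d}$. Then
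$$A_d=A_{<d}\oplus A^d\qquad\text{and}\qquad A^d\cdot A^{d'}\subset A^{d+d'} .$$
So $A$ is isomorphic to its associated graded algebra $R$. This means that $W\simeq X$, which contradicts lemma \ref{algebra}. \fin

\section{The case of the quintic del Pezzo threefold.}

\subsection{Smoothings of the cone.}

Let $V$ be the irreducible representation of dimension $5$ of $\PGL=\PGL(\C)$. Then $\Lambda^2V=E\oplus\g$, where $E$ is irreducible of dimension $7$ and $\g=\mathfrak{sl}_2$. Let
$$G:=\{\psi\in\Lambda^2V:\psi\wedge\psi=0\}$$
be the cone over the Grassmannian $\mathrm{Gr}(2,V)$, and let $p:G\to\g$ be the projection. Recall that $G$ is Cohen--Macaulay of dimension $7$. The manifold $G\setminus0$ has an $\mathrm{SL}(V)$-invariant holomorphic volume form, of weight $5$ under the scalars.

The invariant quadratic form of $V$ identifies the annihilator $E^\perp\subset\Lambda^2V^*$ with the image of $\mathfrak{sl}_2$ in $\mathfrak{so}(V)$. Every non-zero element of $\mathfrak{sl}_2$ has a kernel of dimension $1$ on $V$. Hence
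\begin{equation}\label{rank}
\text{every non-zero skew form in }E^\perp\text{ has rank }4 .
\end{equation}
The tangent space of $G$ at $e_1\wedge e_2$ is $\langle e_1,e_2\rangle\wedge V$, and the forms which annihilate it have rank $\leq2$. So $p$ is a submersion on $G\setminus0$.

It follows that $X:=p^{-1}(0)$ is the normal cone over a smooth threefold $D$ spanning $\PP(E)$. This is the quintic del Pezzo threefold. With $h$ the hyperplane class, it has $c_1=2h$, $h^3=5$, $c_2h=12$ and $c_3=4$. We use two known facts: $\operatorname{Aut}(D)=\PGL$ ([M.-U.~83], [K.-P.-S.~18]), and $D$ has a K\"ahler--Einstein metric [Ch.-Sh.~09].

Dividing the volume form of $G$ by that of $\g$ gives relative volume forms $\Omega_\lambda$ on the fibres of $p$. They are $\PGL$-equivariant and have weight $2$ under the scalars. We give the linear coordinates the degree $2$, so that these forms have degree $4=n$. The Calabi ansatz (see [C.-H.~13], section 1.3.3) makes $X$ a Calabi--Yau cone. For $\lambda\in\g\setminus0$,
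$$\W_\lambda:=\{(x,t)\in E\times\C:\ x+t\lambda\in G\}$$
is a deformation of negative weight of $X$. Its fibre at $t=1$ is the smooth affine fourfold
$$U_\lambda:=\{x\in E:\ (x+\lambda)\wedge(x+\lambda)=0\}.$$
Theorem \ref{existence}, with $\kk=0$ and $c=1$, gives a Ricci-flat metric $g_\lambda$ on $U_\lambda$. Its K\"ahler form is exact and asymptotic to $\omega_0$, and its fourth power is $\Omega_\lambda\wedge\overline\Omega_\lambda$.

\begin{lemma}\label{holonomy}
The cone $X$ is not flat, and $(U_\lambda,g_\lambda)$ has no parallel holomorphic symplectic form.
\end{lemma}

\parag{Proof}
The link of $X$ is simply connected, since $D$ is simply connected and $h$ is primitive. If $X$ were flat it would be $\C^4$. But $X$ is singular.

Let $\alpha$ be a parallel holomorphic symplectic form on $U_\lambda$. The forms $\rho^{-2}\delta_\rho^*\Phi^*\alpha$ subconverge to a parallel holomorphic symplectic form on $X\setminus o$. A parallel $2$-form on a cone has degree $2$, that is, weight $1$ under the scalars. Its contraction with the Euler field is then a nowhere vanishing section of $\Omega_D^1(1)$. This is impossible, since
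$$c_3(\Omega^1_D(1))=-c_3+c_2h-c_1h^2+h^3=-4+12-10+5=3 .$$
\fin

\bigskip

Let $\mathcal G$ be the group of linear or antilinear bijections of $E$ which preserve $X$. Its linear part is $\C^*\times\PGL$, because $\operatorname{Aut}(D)=\PGL$. The choice of a maximal compact subgroup $\mathrm{SO}(3)\subset\PGL$ gives compatible real structures on $V$, $E$ and $\g$. So
$$\mathcal G=(\C^*\times\PGL)\rtimes\Z/2 ,$$
where $\Z/2$ acts by conjugation. This group acts on $\Lambda^2V=E\oplus\g$, with $\C^*$ acting by scalars. It preserves $G$, so that $\gamma(U_\lambda)=U_{\gamma\lambda}$ for $\gamma\in\mathcal G$.

The subgroup $\mathcal G_r$ which preserves $r$ is compact, because the link is compact and spans $E$. Its image in $\PGL\rtimes\Z/2$, the isometry group of hyperbolic $3$-space, has a fixed point. We may therefore choose $\mathrm{SO}(3)$ in such a way that
\begin{equation}\label{compact}
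\mathcal G_r\subset(\C^*\times\mathrm{SO}(3))\rtimes\Z/2 .
\end{equation}
Identify $\g$ with $\C^3$ by a real orthonormal basis, so that $\PGL=\mathrm{SO}_3(\C)$. The function
$$\iota(\lambda):=\frac{|\lambda_1^2+\lambda_2^2+\lambda_3^2|}{|\lambda_1|^2+|\lambda_2|^2+|\lambda_3|^2}\in[0,1]$$
is invariant under the group on the right of (\ref{compact}).

\subsection{The second non-uniqueness theorem.}

\begin{thm}\label{second}
The smooth affine fourfold $U:=U_{(1,0,0)}$ carries AC Calabi--Yau metrics $g^{(s)}$, $s\geq0$, no two of which are homothetic. They are uniformly equivalent and have exact K\"ahler forms, the same volume form and the same asymptotic cone $X$.
\end{thm}

The theorem rests on the following proposition.

\begin{prop}\label{invariant}
If $g_\lambda$ and $g_\mu$ are homothetic, then $\iota(\lambda)=\iota(\mu)$.
\end{prop}

\parag{Proof}
Let $F:U_\lambda\to U_\mu$ be a homothety. By lemma \ref{holonomy}, proposition \ref{homothety} applies to $F$. On both varieties $A_2$ is the space of affine functions on $E$, which has dimension $8$ because $X$ spans $E$. Hence
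$$F(x)=\gamma x+b,$$
where $b\in E$ and $\gamma$ is a linear or antilinear bijection of $E$.

For $x\in X\setminus o$ we have $\rho^{-2}\Phi(\delta_\rho x)\to x$ as $\rho\to\infty$, so $\rho^{-2}F(\Phi(\delta_\rho x))\to\gamma x$. It follows that $\gamma x\in X$ and $r(\gamma x)=\kappa\,r(x)$. Thus $\gamma$ is a positive multiple of an element of $\mathcal G_r$, and (\ref{compact}) gives $\iota(\gamma\lambda)=\iota(\lambda)$.

It remains to show that $\mu=\gamma\lambda$. We have $U_\mu=U_{\gamma\lambda}+b$. So every $x\in U_{\gamma\lambda}$ satisfies
$$(x+\gamma\lambda)\wedge(x+\gamma\lambda)=0\qquad\text{and}\qquad(x+b+\mu)\wedge(x+b+\mu)=0 .$$
Put $\psi:=b+\mu-\gamma\lambda$. Subtracting the two equations shows that $x\wedge\psi$ is constant on $U_{\gamma\lambda}$. This variety lies in no affine hyperplane, so $E\wedge\psi=0$.

If $\psi$ has rank $4$, the map $\wedge\,\psi:\Lambda^2V\to\Lambda^4V$ is onto, and its kernel has dimension $5<\dim E$. If $\psi=e_1\wedge e_2\neq0$, the kernel is $\langle e_1,e_2\rangle\wedge V$. It has dimension $7$, so it would equal $E$. But it is annihilated by a form of rank $2$, contrary to (\ref{rank}). Hence $\psi=0$, and its component in $\g$ gives $\mu=\gamma\lambda$. \fin

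\parag{Proof of theorem \ref{second}}
Put $\lambda(s):=(\cosh s,\,i\sinh s,\,0)$. The rotation $\gamma_s\in\mathrm{SO}_3(\C)$ of angle $is$ about the third axis maps $\lambda(0)$ to $\lambda(s)$. It gives a graded isomorphism $\W_{\lambda(0)}\to\W_{\lambda(s)}$ which preserves $t$ and the relative volume forms. Put
$$g^{(s)}:=\gamma_s^*\,g_{\lambda(s)} .$$
These metrics on $U$ have exact K\"ahler forms and the same volume form. By the remark after lemma \ref{chart}, they are uniformly equivalent and $g^{(s)}$ is asymptotic to $\gamma_s^*\omega_0$. Finally $\iota(\lambda(s))=1/\cosh 2s$ is injective for $s\geq0$, so proposition \ref{invariant} shows that no two of them are homothetic. \fin

\subsection{A metric with zero periods.}

\begin{thm}\label{zero}
For $\lambda=(1,i,0)$ the AC Calabi--Yau fourfold $(U_\lambda,g_\lambda)$ is not flat, and both its K\"ahler form and its holomorphic volume form are exact.
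\end{thm}

\parag{Proof}
The K\"ahler form is exact by construction, and the metric is not flat because its cone is not. The complex rotations about the third axis form a one-parameter subgroup $\gamma:\C^*\to\mathrm{SO}_3(\C)$, which we parametrize so that $\gamma(\theta)\lambda=\theta^{-1}\lambda$. Then $x\mapsto\theta\,\gamma(\theta)x$ is an action of $\C^*$ on $U_\lambda$ which multiplies $\Omega_\lambda$ by $\theta^2$. If $v$ is the holomorphic vector field generating it, Cartan's formula gives $2\,\Omega_\lambda=d(i_v\Omega_\lambda)$. \fin

\parag{Remark}
By Stokes' theorem this manifold has no compact complex submanifold of positive dimension, and no compact special Lagrangian or Cayley submanifold. For comparison, Schiemanowski [Sch.~22] proves that an AC $G_2$-manifold of rate $<-7/2$ is flat if its $4$-form is exact. \hfill$\square$

\subsection{Closing comments.}

In the notation of the introduction, both families are of the form $\omega_\gamma$, with $\gamma$ running through a one-parameter group of automorphisms of the cone which preserve $\Omega_0$. They answer the question of Conlon and Hein in two different senses.

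In theorem \ref{first} the class $\kk$ is fixed and non-zero. If one lets it vary, $\eta_c$ is homothetic to the metric $\omega_c/c$, which has $\gamma=1$ and lies in the class $\kk/c$. In theorem \ref{second} the class is zero, so no such reduction is possible. We do not know whether a family with zero K\"ahler class, or a non-flat example with zero periods, exists in dimension three.

\section{References.}

\begin{itemize}
\item{[A.-D.-H.-L. 15]} Arzhantsev, I., Derenthal, U., Hausen, J. and Laface, A. {\it Cox rings}, Cambridge University Press (2015).

\item{[Be. 26]} Benabida, A. O. {\it A Liouville theorem for some asymptotically conical Calabi--Yau manifolds}, arXiv:2606.04213.

\item{[Ch.-Sh. 09]} Cheltsov, I. and Shramov, C. {\it Extremal metrics on del Pezzo threefolds}, Proc. Steklov Inst. Math. 264 (2009), p. 30--44.

\item{[Chi. 22]} Chiu, S.-K. {\it Nonuniqueness of Calabi--Yau metrics with maximal volume growth}, arXiv:2206.08210.

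\item{[C.-S. 19]} Collins, T. C. and Sz\'ekelyhidi, G. {\it Sasaki--Einstein metrics and K-stability}, Geom. Topol. 23 (2019), p. 1339--1413.

\item{[C.-H. 13]} Conlon, R. J. and Hein, H.-J. {\it Asymptotically conical Calabi--Yau manifolds, I}, Duke Math. J. 162 (2013), p. 2855--2902.

\item{[C.-H. 24]} Conlon, R. J. and Hein, H.-J. {\it Classification of asymptotically conical Calabi--Yau manifolds}, Duke Math. J. 173 (2024), p. 947--1015; arXiv:2201.00870.

\item{[Cy.-Hu. 07]} Cynk, S. and Hulek, K. {\it Higher-dimensional modular Calabi--Yau manifolds}, Canad. Math. Bull. 50 (2007), p. 486--503.

\item{[D.-S. 17]} Donaldson, S. and Sun, S. {\it Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, II}, J. Differential Geom. 107 (2017), p. 327--371.

\item{[G. 79]} Gallot, S. {\it \'Equations diff\'erentielles caract\'eristiques de la sph\`ere}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979), p. 235--267.

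\item{[I.-S. 17]} Ilten, N. and S\"u{\ss}, H. {\it K-stability for Fano manifolds with torus action of complexity 1}, Duke Math. J. 166 (2017), p. 177--204.

\item{[Kl. 25]} Klemmensen, J. J. {\it A Liouville theorem and $C^\alpha$-estimate for Calabi--Yau cones}, arXiv:2502.02361.

\item{[K. 89]} Kronheimer, P. B. {\it A Torelli-type theorem for gravitational instantons}, J. Differential Geom. 29 (1989), p. 685--697.

\item{[K.-P.-S. 18]} Kuznetsov, A., Prokhorov, Yu. and Shramov, C. {\it Hilbert schemes of lines and conics and automorphism groups of Fano threefolds}, Japan. J. Math. 13 (2018), p. 109--185.

\item{[M.-S.-Y. 08]} Martelli, D., Sparks, J. and Yau, S.-T. {\it Sasaki--Einstein manifolds and volume minimisation}, Comm. Math. Phys. 280 (2008), p. 611--673.

\item{[M.-U. 83]} Mukai, S. and Umemura, H. {\it Minimal rational threefolds}, in Lect. Notes in Math. 1016, Springer (1983), p. 490--518.

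\item{[Sch. 22]} Schiemanowski, L. {\it Topology of asymptotically conical Calabi--Yau and $G_2$ manifolds and desingularization of nearly K\"ahler and nearly $G_2$ conifolds}, arXiv:2205.15922.

\item{[S\"u. 18]} S\"u{\ss}, H. {\it On irregular Sasaki--Einstein metrics in dimension 5}, arXiv:1806.00285.

\item{[T.-Y. 91]} Tian, G. and Yau, S.-T. {\it Complete K\"ahler manifolds with zero Ricci curvature, II}, Invent. Math. 106 (1991), p. 27--60.
\end{itemize}

\end{document}
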